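\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem{facts}[thm]{Facts}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rP}{\mathrm{P}}
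\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}

\title[A Tits alternative for equivalence relations]{A Tits alternative for equivalence relations arising from linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a countable linear group, over an arbitrary field, act essentially freely and nonsingularly on a probability space. We prove that every ergodic subequivalence relation of the orbit equivalence relation is either amenable or contains a nonamenable treeable subequivalence relation. When the measure is invariant, every nonamenable one contains the orbits of a free ergodic action of $\F_2$. This answers Gaboriau and Lyons' measurable von Neumann--Day question for all such relations. In the measure preserving case, it follows that every nonamenable subfactor of the crossed product which contains the Cartan subalgebra also contains $\rL(\F_2)$. The proof combines reversible random walks with a measurable ping-pong argument over complete valued fields.
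\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

All equivalence relations in this paper are nonsingular countable Borel equivalence relations on a standard probability space $(X,\nu)$. We call them pmp when they preserve $\nu$. Null sets are neglected.

\subsection*{Introduction}

Tits \cite{Ti72} proved that a nonamenable linear group contains the free group $\F_2$. This fails for general nonamenable groups, but Gaboriau and Lyons \cite{GL09} found a measurable substitute: every nonamenable countable group has a Bernoulli action whose orbits contain those of a free ergodic action of $\F_2$. They asked whether every nonamenable ergodic pmp equivalence relation contains a nonamenable ergodic treeable subequivalence relation. This is the measurable von Neumann--Day problem. As far as we know, it is open in general.

The positive answers we are aware of are of two kinds. The first kind uses independent randomness. Bowen \cite{Bo19} treated all Bernoulli shifts, and Bowen--Hoff--Ioana \cite{BHI18} showed that the answer is positive after passing to a Bernoulli \emph{extension} of the given relation. The second kind applies to the relation itself, but needs a form of negative curvature. It covers relations with infinitely many ends \cite{Gh95}, relations of cost greater than one \cite{KM04, Pi05}, and pmp relations acting properly on bundles of hyperbolic spaces \cite{Bo18}. The last result, due to Bowen, is the closest to ours. It applies to subequivalence relations of free pmp actions of hyperbolic groups, but not to those of $\operatorname{SL}_3(\Z)$.

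In higher rank, the main tool for studying subequivalence relations is Zimmer's theory of cocycles into algebraic groups \cite{Zi81, Zi84}. Drimbe and Houdayer \cite{DH24} used it to prove that orbit equivalence relations of Zariski dense discrete subgroups of simple algebraic groups are strongly prime. Their argument starts from the fact that an amenable relation has no Zariski dense unbounded cocycle into such a group \cite[Theorem 2.6]{DH24}. We show that this remains true when amenability is replaced by the absence of nonamenable treeable subequivalence relations. From a version over arbitrary complete separable valued fields, we deduce a Tits alternative for the equivalence relations of all linear groups.

\subsection*{Statement of the main results}

We say that an ergodic equivalence relation $\sR$ on $(X,\nu)$ is \emph{large} if both of the following hold.
\begin{itemize}
\item[(L1)] The full group $[\sR]$ contains four involutions that generate an essentially free action of $\Z/2\Z \ast \Z/2\Z \ast \Z/2\Z \ast \Z/2\Z$ and whose Radon--Nikodym derivatives take values in $[\re^{-1},\re]$.
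\item[(L2)] If $\sR$ is pmp, then $[\sR]$ contains elements $a,b$, with $a$ ergodic, that generate an essentially free action of $\F_2$.
\end{itemize}
The relation generated by the involutions in (L1) is treeable, and it is nonamenable by Facts \ref{facts-amenable}(iii) below.

\begin{letterthm}\label{thmA}
Let $K$ be any field and $\Gamma<\GL_d(K)$ a countable subgroup. Let $\sR$ be an ergodic equivalence relation that admits a Borel cocycle $\alpha:\sR\to\Gamma$ with amenable kernel. For instance, $\sR$ can be any ergodic subequivalence relation of $\sR(\Gamma\curvearrowright X)$, where $\Gamma\curvearrowright (X,\nu)$ is essentially free and nonsingular.

Then $\sR$ is either amenable or large. In particular, if $\sR$ is nonamenable, it contains a nonamenable treeable subequivalence relation. If moreover $\sR$ is pmp, it contains the orbit equivalence relation of an essentially free ergodic action of $\F_2$.
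\end{letterthm}

No discreteness, finite generation or integrability is assumed, and the free subequivalence relation is found in $\sR$ itself.

Theorem \ref{thmA} does not follow from Tits' theorem, because a subequivalence relation need not contain the graph of any nontrivial element of $\Gamma$. In the nonsingular case this is not the only obstacle, since a free subgroup of $\Gamma$ may act amenably. For dense subgroups of Lie groups acting on homogeneous spaces, nonamenability of the whole orbit equivalence relation was studied by means of dense free subgroups in \cite{CG85, BG07}. Theorem \ref{thmA} also applies to every countable group of piecewise projective homeomorphisms of the line that acts ergodically for the Lebesgue measure class, although such groups have no nonabelian free subgroups \cite{Mo13}.

We obtain the following consequence for group measure space von Neumann algebras.

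\begin{lettercor}\label{corB}
Let $\Gamma$ be a countable linear group and $\Gamma\curvearrowright(X,\nu)$ an essentially free pmp action. Let $N$ be a nonamenable factor such that $\rL^\infty(X)\subset N\subset \rL^\infty(X)\rtimes\Gamma$. Then $N$ contains $\rL^\infty(X)\rtimes\F_2$ for some essentially free ergodic pmp action of $\F_2$ on $X$. In particular, $N$ contains $\rL(\F_2)$.
\end{lettercor}

Our second theorem concerns cocycles that may take uncountably many values. We call a cocycle $\alpha:\sR\to G$ \emph{proper} if, for almost every $x$ and every compact $C\subset G$, only finitely many $y$ satisfy $\alpha(x,y)\in C$.

\begin{letterthm}\label{thmC}
Let $k$ be a local field, $\sR$ an ergodic equivalence relation and $\alpha:\sR\to\GL_d(k)$ a Borel cocycle. Assume that $\sR$ is not large. Then the following assertions hold.
\begin{itemize}
\item[(i)] There is an $\alpha$-equivariant Borel map from $X$ to the space of probability measures on the variety of complete flags in $k^d$.
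\item[(ii)] If $\alpha$ is proper, then $\sR$ is amenable.
\item[(iii)] Assume that $k$ has characteristic zero and that $\alpha$ takes values in $G=\mathbf G(k)$, where $\mathbf G$ is a $k$-isotropic almost $k$-simple $k$-group. Then there is an $\alpha$-equivariant measurable map $X\to G/H$, where $H$ is either compact or the group of $k$-points of a proper $k$-subgroup.
\end{itemize}
\end{letterthm}

Item (iii) is the announced strengthening of \cite[Theorem 2.6]{DH24}. Item (ii) gives the Tits alternative for ergodic subequivalence relations of cross section equivalence relations of free nonsingular actions of closed subgroups of $\GL_d(k)$. This includes the actions of centerless simple Lie groups considered in \cite{Zi81}.

We do not settle the question of Gaboriau and Lyons for arbitrary equivalence relations. Nor do we prove primeness of the von Neumann algebras of the relations studied in \cite{DH24}.

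\subsection*{Comments on the proofs}

We run a reversible random walk on $\sR$. The main step is Proposition \ref{prop-pingpong}: if the walk has a nonconstant equivariant boundary map to some projective space, then $\sR$ is large. A long segment of the walk gives an edge of $\sR$ along which the cocycle is strongly contracting. By reversibility, this edge looks like a segment of the walk from both of its endpoints. We choose four mutually transverse limit directions at each point and match points along edges that leave in the prescribed directions. Such edges cannot form a cycle. That random products play ping-pong is known for groups \cite{Gu90, Ao11}, and our martingale arguments follow Furstenberg \cite{Fu63} and Guivarc'h--Raugi \cite{GR85}.

Tits' proof uses the Zariski closure of the group to select a single local field. For an equivalence relation this is not available, because the algebraic hull of a cocycle depends on the chosen absolute value. We therefore prove that a relation which is not large satisfies a Reiter condition at \emph{every} absolute value of the field of coefficients. The completions need not be locally compact. To deal with them we use the compact space of seminorms, an idea taken from Bader--Duchesne--L\'ecureux \cite{BDL17}. A theorem of Guentner--Higson--Weinberger \cite{GHW05} then lets us assemble these Reiter conditions into amenability.

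\section{Preliminaries}

\subsection{Equivalence relations}

Let $\sR$ be an equivalence relation on $(X,\nu)$. A Borel subset of $\sR$ is \emph{null} if its projection to $X$ is null. Cocycles satisfy $\alpha(x,z)=\alpha(x,y)\alpha(y,z)$, and the kernel of $\alpha$ is the subequivalence relation $\{\alpha=1\}$. A map $f$ on $X$ is \emph{equivariant} if $f(x)=\alpha(x,y)f(y)$ almost everywhere on $\sR$. The Radon--Nikodym cocycle $\Delta$ is defined by the identity
\[
\int_X\sum_{y\in[x]}F(x,y)\rd\nu(x)=\int_X\sum_{y\in[x]}F(y,x)\Delta(y,x)\rd\nu(x)\qquad (F\geq 0).
\]
We write $\|\cdot\|$ for the total variation norm on measures. The relation $\sR$ is \emph{amenable} if there are Borel maps $x\mapsto\lambda^n_x\in\Prob([x])$ such that $\|\lambda^n_x-\lambda^n_y\|\to0$ in measure on $\sR$, for one (equivalently, every) probability measure on $\sR$ with the null sets above.

\begin{facts}\label{facts-amenable}
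\leavevmode
\begin{itemize}
\item[(i)] Amenability is equivalent to hyperfiniteness. It passes to subequivalence relations and to increasing unions.
\item[(ii)] If $X$ is a countable union of Borel sets on each of which the restriction of $\sR$ is amenable, then $\sR$ is amenable.
\item[(iii)] Let $\sG\subset\sR$ be an acyclic Borel graph on which $|\log\Delta|\leq1$. If $\sG$ generates an amenable relation, then $\int_X\deg_{\sG}\rd\nu\leq1+\re<4$.
\end{itemize}
\end{facts}

\begin{proof}
For (i), see \cite{CFW81} and \cite[Chapter II]{KM04}. Item (ii) holds because a relation is hyperfinite when its restriction to a complete section is \cite[Proposition 1.3]{JKL02}.

For (iii), write the relation generated by $\sG$ as an increasing union of finite relations $\mathscr E_n$. Choose in a Borel way a root in each component of $\sG\cap\mathscr E_n$ and orient the edges towards it. The out-degree is at most $1$, so the integral of the in-degree is at most $\re$. Now let $n\to\infty$.
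\end{proof}

The next lemma is a standard exhaustion and stacking argument.

\begin{lem}\label{lem-matching}
Let $\sG\subset\sR$ be a Borel set.
\begin{itemize}
\item[(i)] Assume that $\sG$ is symmetric, misses the diagonal, and meets $U\times U$ for every nonnull Borel set $U$. Then there is an involution $s\in[\sR]$ such that $(x,sx)\in\sG$ almost everywhere.
\item[(ii)] Assume that $\sR$ is pmp, that $\nu$ is nonatomic, and that $\sG$ meets $U\times U'$ for all nonnull Borel sets $U,U'$. Then there is an ergodic $a\in[\sR]$ such that $(x,ax)\in\sG$ almost everywhere.
\end{itemize}
\end{lem}

\begin{proof}
By \cite{FM77}, $\sR$ is the union of the graphs of Borel involutions $\sigma_n$.

(i) At step $n$, match all pairs $(x,\sigma_nx)\in\sG$ whose two points are still unmatched. The set of points that are never matched spans no pair of $\sG$, so it is null.

(ii) Let $\nu(U)=\nu(U')$. The same greedy procedure gives a partial isomorphism from a subset of $U$ to a subset of $U'$, with graph in $\sG$, such that no pair of $\sG$ joins the two leftover sets. These sets have equal measure, so they are null. Thus $U$ can be mapped onto $U'$ along $\sG$.

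Let $(A_n)$ be a sequence in which every member of a countable dense family of Borel sets occurs infinitely often. We construct increasing partial isomorphisms $a_n$, with graph in $\sG$, such that $X=\bigsqcup_{j<h_n}a_n^jB_n$ and $a_n$ is defined off the top level of this tower. Start with $h_0=1$ and $B_0=X$. Given $a_n$, let $f(x)$ be the frequency of $A_n$ in the column above $x\in B_n$. Set $L=n+2$ and split $B_n$ into sets $C_1,\dots,C_L$ of equal measure with $\sup_{C_l}f\leq\inf_{C_{l+1}}f$. Extend $a_n$ by mapping $a_n^{h_n-1}C_l$ onto $C_{l+1}$ along $\sG$, for $l<L$.

Each new column meets every $C_l$ once. Hence the frequency of $A_n$ in it lies between $\frac1L\sum_l\inf_{C_l}f$ and $\frac1L\sum_l\sup_{C_l}f$. So does $\nu(A_n)$, and these two bounds differ by at most $1/L$.

The union $a$ of the $a_n$ belongs to $[\sR]$. If $E$ is $a$-invariant, averaging over the columns of $a_{n+1}$ gives
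\[
\|\mathbf 1_E-\nu(A_n)\|_1\leq\nu(E\triangle A_n)+\frac1{n+2}.
\]
Therefore $E$ is null or conull.
\end{proof}

\subsection{Random walks on equivalence relations}\label{sec-walks}

Fix a probability measure $\bm$ on $\sR$ which has the null sets above, is invariant under $(x,y)\mapsto(y,x)$, and for which $\log\Delta$ is integrable. To obtain one, multiply any probability measure in this class by $(1+|\log\Delta|)^{-1}$, symmetrize and normalize. Its marginal $\mu$ on $X$ is equivalent to $\nu$, and
\[
\bm=\int_X\sum_{y\in[x]}P(x,y)\,\delta_{(x,y)}\rd\mu(x),\qquad P(x,y)>0.
\]
The Markov chain with transition probabilities $P$ is reversible with respect to $\mu$. Let $(\Omega,\bP)$ be the space of its stationary two-sided trajectories $\omega=(x_n)_{n\in\Z}$. The shift $T$ and the reversal $\omega\mapsto\check\omega=(x_{-n})_n$ preserve $\bP$.

Let $G$ be a Polish group acting continuously on a Polish space $Y$, and $\alpha:\sR\to G$ a Borel cocycle. Set $w_n=\alpha(x_0,x_n)$. A \emph{field} on $Y$ is a Borel map $\eta:X\to\Prob(Y)$. It is \emph{stationary} if
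\[
\eta_x=\sum_yP(x,y)\,\alpha(x,y)\eta_y\quad\text{for almost every }x.
\]

An equivariant field $\eta$ defines an \emph{extension} of $\sR$. This is the relation $(x,u)\sim(y,\alpha(y,x)u)$ on $X\times Y$, with the measure $\int\delta_x\otimes\eta_x\rd\mu(x)$. The chain that makes this move with probability $P(x,y)$ is again reversible, and the following facts apply to it as well.

\begin{facts}\label{facts-walk}
\leavevmode
\begin{itemize}
\item[(i)] A bounded measurable function $f$ with $f\leq Pf$ is $\sR$-invariant. If $\sR$ is ergodic, so is $T$.
\item[(ii)] If $Y$ is compact, there is a stationary field on $Y$.
\item[(iii)] If $\eta$ is stationary, then $w_n\eta_{x_n}$ converges weakly, almost surely, to some $\beta_\omega\in\Prob(Y)$. We have $\beta_\omega=\alpha(x_0,x_1)\beta_{T\omega}$ and $\mathbb E[\beta\mid x_0,\dots,x_n]=w_n\eta_{x_n}$.
\item[(iv)] Let $\eta$ be stationary and fix a compatible metric on $Y$. Suppose that $X=\bigcup_rX_r$ is a countable union of Borel sets with the following property: almost surely, for each $r$, the maps $w_n^{-1}$ with $n$ large and $x_n\in X_r$ are uniformly Lipschitz. Then $\eta$ is equivariant.
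\end{itemize}
\end{facts}

\begin{proof}
(i) Since $\int Pf\rd\mu=\int f\rd\mu$, we have $Pf=f$. Then
\[
\int(f(x)-f(y))^2\rd\bm=2\int f(f-Pf)\rd\mu=0.
\]
A stationary Markov chain whose bounded harmonic functions are constant is ergodic.

(ii) The fields form a weak$^*$ compact convex subset of the dual of $\rL^1(X,\mu;C(Y))$. The affine map that defines stationarity is weak$^*$ continuous, so it has a fixed point.

(iii) Apply the martingale convergence theorem in a metrizable compactification of $Y$. The limit is carried by $Y$, because its conditional expectation $\eta_{x_0}$ is.

(iv) Let $D$ be the bounded Lipschitz metric on $\Prob(Y)$, which induces weak convergence. If $\eta$ is not equivariant, there are $r$ and $c>0$ such that the event
\[
\{x_0\in X_r,\ D(\eta_{x_0},\alpha(x_0,x_1)\eta_{x_1})\geq c\}
\]
has positive probability. Almost every trajectory in it returns to it infinitely often. At a large return time $n$, the map $w_n^{-1}$ is $L$-Lipschitz for some $L\geq1$ independent of $n$. Hence $c\leq L\,D(w_n\eta_{x_n},w_{n+1}\eta_{x_{n+1}})$, which contradicts (iii).
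\end{proof}

\subsection{Projective spaces over valued fields}\label{sec-proj}

By a \emph{valued field} $k$ we mean $\R$, $\C$, or a complete separable field with a nontrivial non-archimedean absolute value. We do not assume local compactness. Give $V=k^d$, its dual and its exterior powers the Euclidean norm in the archimedean case and the maximum norm otherwise. On the projective spaces, set
\[
\rho(v,v')=\frac{\|v\wedge v'\|}{\|v\|\|v'\|},\qquad\langle\ell,v\rangle=\frac{|\ell(v)|}{\|\ell\|\|v\|}\qquad(v,v'\in\rP(V),\ \ell\in\rP(V^*)).
\]
The metric $\rho$ is complete and separable. The pairing $\langle\cdot,\cdot\rangle$ is $2$-Lipschitz in each variable. An element $g\in\GL(V)$ acts with Lipschitz constant at most $(\|g\|\|g^{-1}\|)^2$.

Each $g\in\GL(V)$ can be written as
\[
g=u\operatorname{diag}(a_1,\dots,a_d)u',\qquad |a_1|\geq\dots\geq|a_d|,
\]
with linear isometries $u,u'$. In the non-archimedean case this is Gaussian elimination with pivots of maximal absolute value. Fix a Borel choice of such decompositions. For $d\geq2$ set
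\[
\varepsilon(g)=|a_2/a_1|,\qquad p(g)=ue_1\in\rP(V),\qquad\ell(g)=e_1^*u'\in\rP(V^*).
\]
For $g,h\in\GL(V)$ and $v\in\rP(V)$ we have
\begin{equation}\label{eq-contract}
\rho(gv,p(g))\leq\frac{\varepsilon(g)}{\langle\ell(g),v\rangle},\qquad
\rho(\ell(gh),\ell(h))\leq\frac{\varepsilon(h)}{\langle\ell(g),p(h)\rangle}.
\end{equation}
Indeed, with unit representatives, $\|gv\wedge p(g)\|\leq\varepsilon(g)\|g\|$ and $\|gv\|\geq\|g\|\langle\ell(g),v\rangle$. This gives the first inequality. For the second, $\ell(gh)$ is represented by $\xi gh$, where $\xi$ is a unit linear form with $\|\xi gh\|=\|gh\|$. We have $\|\xi gh\wedge\ell(h)\|\leq\varepsilon(h)\|h\|\|g\|$, while $\|gh\|\geq\|h\|\|g\|\langle\ell(g),p(h)\rangle$.

A measure $\eta\in\Prob(\rP(V))$ is \emph{proper} if it vanishes on every hyperplane. Using unit representatives, define
\[
\theta_\eta(t)=\eta^{\otimes d}\big(\{|\det(v_1,\dots,v_d)|\leq dt\}\big)^{1/d}\qquad(t>0).
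\]
This is upper semicontinuous in $\eta$. If $\eta$ is proper, then $d$ independent samples are almost surely linearly independent, so $\theta_\eta(t)\to0$ as $t\to0$. If $\langle\ell,v_i\rangle\leq t$ for all $i$, expanding along a row in coordinates where $\ell=e_1^*$ shows that $|\det(v_1,\dots,v_d)|\leq dt$. Hence
\begin{equation}\label{eq-uniform}
\eta(\{v\mid\langle\ell,v\rangle\leq t\})\leq\theta_\eta(t)\quad\text{for every }\ell\in\rP(V^*).
\end{equation}

\begin{lem}\label{lem-linear}
Let $g\in\GL(V)$ and $\eta\in\Prob(\rP(V))$, and assume that $\theta_\eta(t)\leq1/4$.
\begin{itemize}
\item[(i)] If $d\geq2$ and $g\eta$ gives mass greater than $1/2$ to the ball of center $q$ and radius $r$, then $\varepsilon(g)\leq2r/t^2$ and $\rho(p(g),q)\leq r+2r/t^3$.
\item[(ii)] If $\theta_{g\eta}(t)\leq1/4$, then $\|g\|\|g^{-1}\|\leq t^{-2}$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\ell_i=e_i^*u'$.

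(i) By \eqref{eq-uniform}, there is a unit vector $v$ with $gv$ in the ball and $|\ell_1(v)|>t$. The form $\xi=\ell_1(v)\ell_2-\ell_2(v)\ell_1$ has norm greater than $t$. So there is a unit vector $v'$ with $gv'$ in the ball and $|\xi(v')|>t^2$. Then
\[
2r\geq\rho(gv,gv')\geq\frac{|a_1a_2|\,|\xi(v')|}{|a_1|^2}\geq\varepsilon(g)t^2.
\]
The second bound follows by applying \eqref{eq-contract} to $v$.

(ii) There is a unit vector $v$ with $|\ell_1(v)|>t$ and $\langle e_d^*u^{-1},gv\rangle>t$. The latter quantity is at most $|a_d|/(|a_1|t)$.
\end{proof}

For $\eta\in\Prob(\rP(V))$, let $j(\eta)$ be the least dimension of a subspace $W$ with $\eta(\rP(W))>0$. Distinct subspaces of this dimension meet in $\eta$-null sets. So their masses have a maximum $c(\eta)$, which is attained on a finite set $\sW(\eta)$ of subspaces. For $W\in\sW(\eta)$, the normalized restriction of $\eta$ to $\rP(W)$ is proper in $W$. By the Lusin--Novikov theorem and induction on the dimension, $j$, $c$ and $\sW$ are Borel functions of $\eta$.

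\subsection{Absolute values on finitely generated rings}

We use the following result on the discrete embeddability of finitely generated fields.

\begin{thm}[{\cite[Section 2]{GHW05}}]\label{thm-GHW}
Let $A$ be a finitely generated integral domain. There is a sequence $(|\cdot|_n)_n$ of absolute values on its field of fractions, each archimedean or discrete, such that the set
\[
\{a\in A\mid |a|_n\leq C_n\text{ for all }n\}
\]
is finite for every sequence $(C_n)_n$ of positive numbers.
\end{thm}

\section{Proofs of the main results}

In this section $\sR$ is an ergodic equivalence relation, equipped with the random walk of Section \ref{sec-walks}.

\subsection{Ping-pong along a random walk}

\begin{prop}\label{prop-pingpong}
Let $k$ be a valued field, $V=k^d$, and $\alpha:\sR\to\GL(V)$ a Borel cocycle. Let $\varphi:\Omega\to\rP(V)$ be a measurable map that depends only on $(x_n)_{n\geq0}$ and satisfies $\varphi(\omega)=\alpha(x_0,x_1)\varphi(T\omega)$. If $\varphi$ is not almost surely a function of $x_0$, then $\sR$ is large.
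\end{prop}

\begin{proof}
Let $\eta_x$ be the law of $\varphi$ given $x_0=x$. By the Markov property, the law of $\varphi$ given $x_0,\dots,x_n$ is $w_n\eta_{x_n}$. So $\eta$ is stationary and $w_n\eta_{x_n}\to\delta_\varphi$ almost surely.

\begin{claim}
We may assume that $d\geq2$ and that almost every $\eta_x$ is proper.
\end{claim}

Let $j$ be the essential infimum of $j(\eta_x)$. Let $c(x)$ be the largest $\eta_x$-mass of a $j$-dimensional subspace. Stationarity gives $c\leq Pc$, so $c$ is a positive constant by Facts \ref{facts-walk}(i).

Let $W\in\sW(\eta_x)$. The identity
\[
c=\sum_yP(x,y)\,\eta_y(\rP(\alpha(y,x)W))
\]
forces $\alpha(y,x)W\in\sW(\eta_y)$ for all $y\in[x]$. Thus, for the walk started at $x$, the conditional probability of the event $\{\varphi\in\rP(W)\}$ given $x_0,\dots,x_n$ equals $c$ for every $n$. It converges to the indicator of this event, so $c=1$.

Hence $\sW(\eta_x)$ consists of a single subspace $W_x$, which depends equivariantly on $x$, and $\eta_x$ is a proper measure on $\rP(W_x)$. As $\varphi$ is not a function of $x_0$, we have $j\geq2$. A Borel choice of bases of the spaces $W_x$ replaces $\alpha$ by a cocycle into $\GL_j(k)$. This proves the claim.

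\medskip

Next we modify the walk in order to control $\Delta$. If $\sR$ is pmp, we leave it unchanged. Otherwise, consider the chain on $X\times\R$ that moves from $(x,s)$ to $(y,s+\log\Delta(x,y))$ with probability $P(x,y)$. It is reversible with respect to $\mu\otimes\operatorname{Leb}$. The function $\log\Delta(x_0,x_1)$ is integrable and has mean zero, by the symmetry of $\bm$. Since $T$ is ergodic, the associated skew product is conservative by Atkinson's theorem \cite{At76}. Therefore the first return chain on $X\times[0,1]$ is well defined. It is reversible, because the reversal of an excursion is an excursion.

For the rest of the proof, $(\Omega,\bP,T)$ refers to this chain, and $x_n$ is the $X$-component of its state at time $n$. In both cases the chain is stationary and reversible, and has the following properties.
\begin{itemize}
\item Each $x_n$ has law $\mu$, and $|\log\Delta(x_0,x_n)|\leq1$.
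\item Almost surely $w_n\eta_{x_n}\to\delta_\varphi$, since we have only passed to a subsequence. In particular, $\varphi$ is a function of the forward trajectory.
\item Given the state at time $0$, the law of $\varphi$ is $\eta_{x_0}$.
\end{itemize}

For $(x,y)\in\sR$, set
\begin{align*}
z(x,y)&=\big(p(\alpha(x,y)),\,\ell(\alpha(y,x))\big)\in\rP(V)\times\rP(V^*),\\
\varepsilon(x,y)&=\max\big(\varepsilon(\alpha(x,y)),\varepsilon(\alpha(y,x))\big).
\end{align*}
We denote by $\rho$ also the maximum metric on $\rP(V)\times\rP(V^*)$.

\begin{claim}\label{claim-converge}
In probability, $\varepsilon(x_0,x_n)\to0$ and $z(x_0,x_n)$ converges to a limit $\zeta(\omega)$ whose first component is $\varphi(\omega)$.
\end{claim}

The probability that $\theta_{\eta_{x_n}}(t)\leq1/4$ does not depend on $n$ and tends to $1$ as $t\to0$. So Lemma \ref{lem-linear}(i) shows that $\varepsilon(w_n)\to0$ and $p(w_n)\to\varphi$ in probability.

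Let $\varphi_n^-$ be the value of $\varphi$ on the reversal of $T^n\omega$, and set $h_n=\alpha(x_n,x_0)$. By reversibility, $\varepsilon(h_n)\to0$ and $\rho(p(h_n),\varphi_n^-)\to0$ in probability. In particular, $\varepsilon(x_0,x_n)\to0$.

Let $l\geq1$ and $g=\alpha(x_{n+l},x_n)$, so that $h_{n+l}=gh_n$. Given the state at time $n$, the variable $\varphi_n^-$ has law $\eta_{x_n}$ and is independent of $g$. By \eqref{eq-uniform},
\[
\bP\big(\langle\ell(g),\varphi_n^-\rangle\leq t\big)\leq\int_X\theta_{\eta_x}(t)\rd\mu(x).
\]
The right-hand side does not depend on $n$ or $l$, and tends to $0$ with $t$. The second inequality in \eqref{eq-contract} now shows that $\rho(\ell(h_{n+l}),\ell(h_n))\to0$ in probability as $n\to\infty$, uniformly in $l$. Since $\rP(V^*)$ is complete, this proves the claim.

\medskip

Let $\kappa_x$ be the law of $\zeta$ given $x_0=x$. Its first marginal $\eta_x$ is proper, and hence nonatomic. So $\kappa_x^{\otimes4}$-almost every quadruple $(p_i,\ell_i)_{1\leq i\leq4}$ lies in $(\operatorname{supp}\kappa_x)^4$ and satisfies $\langle\ell_i,p_j\rangle>0$ and $p_i\neq p_j$ for $i\neq j$. By measurable selection \cite[Theorem 18.1]{Ke95}, we may choose such a quadruple $z_i(x)=(p_i(x),\ell_i(x))$ as a Borel function of almost every $x$. Set
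\[
r(x)=\tfrac1{10}\min_{i\neq j}\min\big(\langle\ell_i(x),p_j(x)\rangle,\ \rho(p_i(x),p_j(x))\big)\in(0,\tfrac1{10}].
\]
For $i,i'\in\{1,\dots,4\}$, let $\sG_{i,i'}$ be the set of $(x,y)\in\sR$ such that
\begin{gather*}
\rho(z(x,y),z_i(x))\leq r(x)/2,\qquad\rho(z(y,x),z_{i'}(y))\leq r(y)/2,\\
\varepsilon(x,y)\leq r(x)r(y),\qquad|\log\Delta(x,y)|\leq1.
\end{gather*}
The flip exchanges $\sG_{i,i'}$ and $\sG_{i',i}$. These sets miss the diagonal, because $\varepsilon(x,x)=1$.

\begin{claim}\label{claim-edges}
Let $U,U'\subset X$ be nonnull. Then $\sG_{i,i}\cap(U\times U)$ is nonnull for every $i$. If $\sR$ is pmp, then $\sG_{i,i'}\cap(U\times U')$ is nonnull for all $i,i'$.
\end{claim}

In the first case, put $U'=U$ and $i'=i$. Consider the events
\begin{align*}
E&=\{x_0\in U,\ \rho(\zeta(\omega),z_i(x_0))<r(x_0)/4\},\\
E'&=\{x_0\in U',\ \rho(\zeta(\check\omega),z_{i'}(x_0))<r(x_0)/4\}.
\end{align*}
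They have positive probability, because the points $z_i(x)$ lie in $\operatorname{supp}\kappa_x$. We show that
\begin{equation}\label{eq-return}
\limsup_n\bP(E\cap T^{-n}E')>0.
\end{equation}
If $\sR$ is pmp, this follows from the ergodicity of $T$. If $U'=U$ and $i'=i$, then $E$ and $E'$ are independent and equally likely given the state at time $0$. So $\bP(E\cap E')>0$, and \eqref{eq-return} follows from the mean ergodic theorem applied to $\mathbf 1_{E\cap E'}$.

By Claim \ref{claim-converge} and reversibility, the following three conditions hold with probability tending to $1$:
\begin{itemize}
\item $z(x_0,x_n)$ is within $r(x_0)/4$ of $\zeta(\omega)$;
\item $z(x_n,x_0)$ is within $r(x_n)/4$ of the value of $\zeta$ on the reversal of $T^n\omega$;
\item $\varepsilon(x_0,x_n)\leq r(x_0)r(x_n)$.
\end{itemize}
Together with \eqref{eq-return}, this gives an $n$ for which $(x_0,x_n)\in\sG_{i,i'}\cap(U\times U')$ with positive probability. This proves the claim.

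\begin{claim}\label{claim-acyclic}
Let $n\geq1$ and $(y_{l-1},y_l)\in\sG_{i_l,i'_l}$ for $1\leq l\leq n$. If $i'_l\neq i_{l+1}$ for all $l<n$, then $y_0\neq y_n$.
\end{claim}

Let $B_j(x)\subset\rP(V)$ be the closed ball of center $p_j(x)$ and radius $r(x)$. Take $(x,y)\in\sG_{i,i'}$, an index $j\neq i'$, and $v\in B_j(y)$. The form $\ell(\alpha(x,y))$ is within $r(y)/2$ of $\ell_{i'}(y)$, so
\[
\langle\ell(\alpha(x,y)),v\rangle\geq10r(y)-r(y)-2r(y)\geq2r(y).
\]
By \eqref{eq-contract}, $\alpha(x,y)v$ is within $r(x)/2$ of $p(\alpha(x,y))$. Therefore
\[
\alpha(x,y)B_j(y)\subset B_i(x).
\]
Now choose $j\notin\{i_1,i'_n\}$. Iterating this inclusion gives $\alpha(y_0,y_n)p_j(y_n)\in B_{i_1}(y_0)$. If $y_0=y_n$, then $\alpha(y_0,y_n)=1$ and so $p_j(y_0)\in B_{i_1}(y_0)$. This contradicts the definition of $r$ and proves the claim.

\medskip

By Claim \ref{claim-edges} and Lemma \ref{lem-matching}(i), there are involutions $s_1,\dots,s_4\in[\sR]$ with $(x,s_ix)\in\sG_{i,i}$ almost everywhere. By Claim \ref{claim-acyclic}, every nonempty reduced word in them moves almost every point. This is (L1).

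If $\sR$ is pmp, then (L1) implies that $\nu$ is nonatomic. Lemma \ref{lem-matching}(ii) gives ergodic elements $a,b\in[\sR]$ with $(x,ax)\in\sG_{1,2}$ and $(x,bx)\in\sG_{3,4}$ almost everywhere. Then $(x,a^{-1}x)\in\sG_{2,1}$ and $(x,b^{-1}x)\in\sG_{4,3}$, so Claim \ref{claim-acyclic} applies to every nonempty reduced word in $a$ and $b$. This is (L2).
\end{proof}

\subsection{From stationary fields to equivariant fields}

\begin{prop}\label{prop-stiff}
Assume that $\sR$ is not large. Let $k$ be a valued field, $V=k^d$, $\alpha:\sR\to\GL(V)$ a Borel cocycle and $\eta$ a stationary field on $\rP(V)$. Then there is an equivariant field $\tilde\eta$ on $\rP(V)$ such that $\tilde\eta_x\ll\eta_x$ for almost every $x$.
\end{prop}

\begin{proof}
Let $\beta_\omega$ be the limit given by Facts \ref{facts-walk}(iii). The quantities $j(\beta_\omega)$, $c(\beta_\omega)$ and $|\sW(\beta_\omega)|$ are $T$-invariant, so they are constants $j$, $c$ and $N$.

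Send a set of $N$ subspaces of dimension $j$ to the product of their Pl\"ucker vectors in $\rP(\operatorname{Sym}^N(\Lambda^jV))$. This map is equivariant, and it is injective by unique factorization in the symmetric algebra. Proposition \ref{prop-pingpong}, applied to the image of $\sW(\beta_\omega)$, shows that $\sW(\beta_\omega)=\sW_{x_0}$ depends only on $x_0$. The map $x\mapsto\sW_x$ is then equivariant.

Consider the extension of $\sR$ defined by the uniform measures on the sets $\sW_x$. For $W\in\sW_x$, set
\[
\eta'_{(x,W)}=c^{-1}\eta_x|_{\rP(W)}.
\]
Given $x_0=x$, this is the expectation of $\beta'=c^{-1}\beta_\omega|_{\rP(W)}$. Since $\beta'$ is almost surely a proper probability measure on $\rP(W)$, so is $\eta'_{(x,W)}$. A Borel choice of bases of the spaces $W$ turns $\eta'$ into a stationary field on $\rP(k^j)$, for a cocycle of the extension with values in $\GL_j(k)$. Its martingale limit is $\beta'$.

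We check the hypothesis of Facts \ref{facts-walk}(iv), with
\[
X'_r=\{x'\mid\theta_{\eta'_{x'}}(1/r)\leq1/4\}\qquad(r\geq1).
\]
Fix $r$ and a typical trajectory $(x'_n)$ of the extension, with cocycle values $w'_n$. Choose $t\leq1/r$ with $\theta_{\beta'}(t)<1/4$. By upper semicontinuity, $\theta_{w'_n\eta'_{x'_n}}(t)\leq1/4$ for all large $n$. If in addition $x'_n\in X'_r$, then Lemma \ref{lem-linear}(ii) shows that $(w'_n)^{-1}$ is $t^{-4}$-Lipschitz.

Hence $\eta'$ is equivariant, and we may take $\tilde\eta_x=\frac1N\sum_{W\in\sW_x}\eta'_{(x,W)}$.
\end{proof}

The flags of a given type in $V$ form a closed subset of the projective space of a tensor product of exterior powers of $V$. So if $\sR$ is not large, a stationary field on a flag variety yields an equivariant field on the same flag variety.

\subsection{Reiter's condition at one absolute value}

Let $Z$ be a standard Borel $\GL_d(k)$-space. We say that $\alpha:\sR\to\GL_d(k)$ satisfies \emph{Reiter's condition on $Z$} if there are Borel maps $\xi^n:X\to\Prob(Z)$ such that
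\[
\int_{\sR}\|\xi^n_x-\alpha(x,y)\xi^n_y\|\rd\bm(x,y)\to0.
\]

\begin{lem}\label{lem-local}
Assume that $\sR$ is not large and that $k$ is a local field. Then every Borel cocycle $\alpha:\sR\to G=\GL_d(k)$ admits an equivariant field on the variety of complete flags, and satisfies Reiter's condition on $G$.
\end{lem}

\begin{proof}
The variety of complete flags $G/B$ is compact. Facts \ref{facts-walk}(ii) and Proposition \ref{prop-stiff} give an equivariant field $\eta$ on it.

The group $B$ is solvable, so there are $\lambda_n\in\Prob(B)$ with $\|b\lambda_n-\lambda_n\|\to0$ for every $b\in B$. Let $\sigma:G/B\to G$ be a Borel section. For all $g\in G$ and $F\in G/B$, we have $\|g\sigma(F)\lambda_n-\sigma(gF)\lambda_n\|\to0$. By dominated convergence, the maps $\xi^n_x=\int\sigma(F)\lambda_n\rd\eta_x(F)$ are as required.
\end{proof}

Now let $k$ be non-archimedean. Norms and seminorms are understood to be ultrametric. Let $\mathscr N_d$ be the set of norms on $k^d$, with the action $gN=N\circ g^{-1}$ and the invariant metric
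\[
(N,N')\mapsto\sup_{v\neq0}|\log N(v)-\log N'(v)|.
\]
This is finite because $k$ is complete. The space $\mathscr N_d$ is complete. It is separable because $k$ is separable and the norms that are diagonal in some basis are dense \cite[Theorem 3.15]{vR78}.

Let $\mathscr S_d$ be the set of nonzero seminorms on $k^d$ modulo positive scalars. We represent its points by seminorms with $\max_iN(e_i)=1$. These are $1$-Lipschitz, so $\mathscr S_d$ is compact and metrizable for pointwise convergence, and $\GL_d(k)$ acts continuously on it. The kernel of $N$ is $W$ exactly when $N$ is comparable to the distance to $W$, so the kernel is a Borel function of $N$. The points with zero kernel form a Borel copy of the Polish metric space $\mathscr N_d/\R_{>0}$, on which $\GL_d(k)$ acts by isometries.

\begin{lem}\label{lem-nonarch}
Assume that $\sR$ is not large and that $k$ is a non-archimedean valued field. Then every Borel cocycle $\alpha:\sR\to\GL_d(k)$ satisfies Reiter's condition on $\mathscr N_d$.
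\end{lem}

\begin{proof}
Choose a decomposition $d=d_1+\dots+d_r$ into positive integers, with $r$ maximal, such that there is an equivariant field $\eta$ on the variety $\Fl$ of flags with successive quotients of dimensions $d_1,\dots,d_r$. The trivial decomposition shows that such a choice exists.

Pass to the extension of $\sR$ defined by $\eta$. Choose a Borel map $\sigma:\Fl\to\GL_d(k)$ such that $\sigma(F)$ sends the standard flag to $F$. The cocycle
\[
\alpha'((x,F),(y,F'))=\sigma(F)^{-1}\alpha(x,y)\sigma(F')
\]
is block upper triangular. For each $i$, its $i$th diagonal block admits a stationary field $\zeta^i$ on $\mathscr S_{d_i}$, by Facts \ref{facts-walk}(ii).

Suppose that, on a nonnull set, $\zeta^i$ charges the seminorms whose kernel has a given dimension $c>0$. Such a seminorm $N$ refines $F$, by insertion of the subspace $\sigma(F)(k^{d_1+\dots+d_{i-1}}\oplus\ker N)$. Push this part of $\zeta^i_{(x,F)}$ forward to the refined flags and integrate against $\rd\eta_x(F)$. We obtain a stationary field of finite measures over $X$ on a variety of flags of length $r+1$. Its total mass is a positive constant, by Facts \ref{facts-walk}(i). After normalization, Proposition \ref{prop-stiff} contradicts the maximality of $r$.

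So each $\zeta^i$ is carried by $\mathscr N_{d_i}/\R_{>0}$. The action on this space is isometric, so $\zeta^i$ is equivariant by Facts \ref{facts-walk}(iv). Set $\zeta=\zeta^1\otimes\dots\otimes\zeta^r$.

For normalized norms $\mathbf N=(N_1,\dots,N_r)$ and $s\in\R^r$, define a norm on $k^d=\bigoplus_ik^{d_i}$ by
\[
\mathbf N^s(v)=\max_i\re^{s_i}N_i(v_i).
\]
Let $b$ be block upper triangular with diagonal blocks $b_i$. Write $b_iN_i=\re^{c_i}N_i'$ with $N_i'$ normalized, and
\[
b^{-1}=(1+u)\operatorname{diag}(b_1^{-1},\dots,b_r^{-1})
\]
with $u$ strictly block upper triangular. When all the differences $s_{i+1}-s_i$ are large enough, $u$ has operator norm less than $1$ for $\mathbf N^s$. Then $1+u$ is an isometry of $\mathbf N^s$, and so
\[
b\,\mathbf N^s=(\mathbf N')^{s+(c_1,\dots,c_r)}.
\]
Let $\lambda_n(\mathbf N)$ be the law of $\mathbf N^s$ for $s$ uniformly distributed in $\prod_i[2in,(2i+1)n]$. The last identity shows that $\|b\lambda_n(\mathbf N)-\lambda_n(\mathbf N')\|\to0$. By the equivariance of $\eta$ and $\zeta$ and dominated convergence, the maps
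\[
\xi^n_x=\iint\sigma(F)\lambda_n(\mathbf N)\rd\zeta_{(x,F)}(\mathbf N)\rd\eta_x(F)
\]
are as required.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

A large relation is nonamenable, by Facts \ref{facts-amenable}(i) and (iii). Assume that $\sR$ is not large. We prove that it is amenable.

We may assume that $K$ is countable. For a finitely generated subring $A\subset K$, set $\Lambda=\GL_d(A)$ and $\sR_A=\alpha^{-1}(\Lambda)$. The relation $\sR$ is an increasing union of relations of this form. So it suffices to fix $A$ and prove that $\sR_A$ is amenable.

\begin{claim}\label{claim-reiter}
For every $\epsilon>0$, there is a Borel map $\chi:X\to\Prob(\Lambda)$ such that
\[
\int_{\sR_A}\|\chi_x-\alpha(x,y)\chi_y\|\rd\bm(x,y)\leq3\epsilon.
\]
\end{claim}

Take the absolute values $(|\cdot|_n)_{n\geq1}$ of Theorem \ref{thm-GHW}, discarding the trivial ones, and extend each of them to $K$. For each $n$ we obtain an embedding of $K$ into a valued field $k_n$, which we take to be $\C$ in the archimedean case. Set $Z_n=\GL_d(\C)$ in that case, and let $Z_n$ be the space of norms on $k_n^d$ otherwise. By Lemmas \ref{lem-local} and \ref{lem-nonarch}, there are Borel maps $\xi^{(n)}:X\to\Prob(Z_n)$ such that
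\[
\int_{\sR}\|\xi^{(n)}_x-\alpha(x,y)\xi^{(n)}_y\|\rd\bm\leq2^{-n}\epsilon.
\]
Choose $B_n\subset Z_n$, a compact set in the archimedean case and a ball otherwise, such that $\int_X\xi^{(n)}_x(B_n)\rd\mu\geq1-2^{-n}\epsilon$. Let $\Lambda$ act diagonally on $Z=\prod_nZ_n$, and set $B=\prod_nB_n$ and $\xi_x=\bigotimes_n\xi^{(n)}_x$. Then
\begin{equation}\label{eq-product}
\int_{\sR_A}\|\xi_x-\alpha(x,y)\xi_y\|\rd\bm\leq\epsilon,\qquad\int_X\xi_x(B)\rd\mu\geq1-\epsilon.
\end{equation}

If $\gamma\in\Lambda$ and $\gamma B\cap B\neq\emptyset$, then for each $n$ the entries of $\gamma$ are bounded for $|\cdot|_n$ by a constant depending only on $B_n$. By Theorem \ref{thm-GHW}, there are only finitely many such $\gamma$. So for $z\in\Lambda B$, the set $\{\gamma\in\Lambda\mid\gamma^{-1}z\in B\}$ is finite and nonempty. Let $q(z)$ be the uniform measure on it. The map $q:\Lambda B\to\Prob(\Lambda)$ is Borel and $\Lambda$-equivariant. Set
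\[
\chi_x=\int_{\Lambda B}q(z)\rd\xi_x(z)+\big(1-\xi_x(\Lambda B)\big)\delta_1.
\]
The claim follows from \eqref{eq-product}.

\medskip

Consider the equivalence relation on $X\times\Lambda$ given by $(x,\gamma)\sim(y,\alpha(y,x)\gamma)$ for $(x,y)\in\sR_A$. Its restriction to each $X\times\{\gamma\}$ is a copy of $\ker\alpha$. So it is amenable, by Facts \ref{facts-amenable}(ii). The class of $(x,\gamma)$ projects bijectively onto $[x]_{\sR_A}$. We thus obtain Borel maps $(x,\gamma)\mapsto\lambda^n_{x,\gamma}\in\Prob([x]_{\sR_A})$ such that, for every $\gamma$,
\[
\|\lambda^n_{x,\gamma}-\lambda^n_{y,\alpha(y,x)\gamma}\|\to0\quad\text{in measure on }\sR_A.
\]
Take $\chi$ as in Claim \ref{claim-reiter} and set $\lambda^n_x=\sum_\gamma\chi_x(\gamma)\lambda^n_{x,\gamma}$. For $(x,y)\in\sR_A$, we have
\[
\|\lambda^n_x-\lambda^n_y\|\leq\|\chi_x-\alpha(x,y)\chi_y\|+\sum_\gamma\chi_x(\gamma)\|\lambda^n_{x,\gamma}-\lambda^n_{y,\alpha(y,x)\gamma}\|.
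\]
Hence $\limsup_n\int_{\sR_A}\|\lambda^n_x-\lambda^n_y\|\rd\bm\leq3\epsilon$. Since $\epsilon$ is arbitrary, $\sR_A$ is amenable. This proves Theorem \ref{thmA}. \qed

\subsection{Proof of Corollary \ref{corB}}

A von Neumann algebra between $\rL^\infty(X)$ and $\rL^\infty(X)\rtimes\Gamma$ is of the form $\rL(\mathscr S)$ for a subequivalence relation $\mathscr S\leq\sR(\Gamma\curvearrowright X)$ \cite{Ao03}. Since $N=\rL(\mathscr S)$ is a nonamenable factor, $\mathscr S$ is ergodic and nonamenable. By Theorem \ref{thmA}, it contains $\sR(\F_2\curvearrowright X)$ for an essentially free ergodic pmp action. Therefore $N\supset\rL^\infty(X)\rtimes\F_2\supset\rL(\F_2)$. \qed

\subsection{Proof of Theorem \ref{thmC}}

(i) This is part of Lemma \ref{lem-local}.

(ii) Let $\xi^n:X\to\Prob(\GL_d(k))$ be given by Lemma \ref{lem-local}. Fix a proper left invariant compatible metric on $\GL_d(k)$. Since $\alpha$ is proper, for each $g\in\GL_d(k)$ the distance from $g$ to $\alpha(x,z)$ is minimized by a finite nonempty set of points $z\in[x]$. Let $q_x(g)$ be the uniform measure on this set. By left invariance, $q_x(\alpha(x,y)g)=q_y(g)$. So the measures $\lambda^n_x=\int q_x(g)\rd\xi^n_x(g)$ satisfy
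\[
\|\lambda^n_x-\lambda^n_y\|\leq\|\xi^n_x-\alpha(x,y)\xi^n_y\|,
\]
and $\sR$ is amenable.

(iii) Let $\mathbf P<\mathbf G$ be a minimal parabolic $k$-subgroup. By Chevalley's theorem, the compact space $G/\mathbf P(k)$ embeds equivariantly in the projective space of a $k$-representation of $\mathbf G$. Facts \ref{facts-walk}(ii) and Proposition \ref{prop-stiff} give an equivariant map $X\to\Prob(G/\mathbf P(k))$. The proof of \cite[Theorem 2.6]{DH24} uses amenability only to produce such a map, and afterwards uses only the ergodicity of $\sR$. It therefore yields the stated conclusion. \qed

\end{document}
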